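\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sharp asymptotics for invariant distributions and transition times of dynamical systems with fast random switching}
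\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the sharp asymptotics, as the switching rate $\alpha$ tends to infinity, of Markov processes obtained by random switching between vector fields. Suppose that the optimal path out of an attracting equilibrium of the averaged flow is unique, nondegenerate, and ends at a saddle. Then the exit time is asymptotically exponential, with mean equivalent to $\kappa^{-1}e^{\alpha v}$ for an explicit $\kappa$. For bistable systems this determines, up to a factor $1+o(1)$, the mass that an invariant distribution gives to each well and its profile in the well. No ellipticity, reversibility or explicit invariant measure is needed. The proof also covers irreversible small noise diffusions, where it yields the Eyring--Kramers formula predicted by Bouchet and Reygner.
\end{abstract}

\tableofcontents

\section{Introduction}

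This paper computes, up to a factor $1+o(1)$, the invariant distributions and the transition times of a dynamical system that switches rapidly, and at random, between finitely many vector fields.

The system is the \emph{piecewise deterministic Markov process} (PDMP) $(X_t,I_t)$ in which $X_t$ follows the vector field $F_{I_t}$ while $I_t$ jumps from $i$ to $j$ at rate $\alpha a_{ij}(X_t)$. Under bracket conditions its invariant distributions have densities (\cite{BH}, \cite{BLMZ}). These may be unbounded when $\alpha$ is small \cite{BHLM}, and Bena\"im and Tough (\cite{BT22}, \cite{BT23}) gave conditions under which they are $C^k$ when $\alpha$ is large. Regularity, however, does not tell where the mass lies.

For large $\alpha$ the process stays close to an averaged flow. If this flow is globally attracted to a point, the invariant distribution concentrates there, and Monmarch\'e and Strickler \cite{MoS} expand it in powers of $1/\alpha$. If it has several attracting points, as in models of genetic switches, the mass is shared out by transitions that take an exponentially long time. Large deviation theory (\cite{FW}, \cite{FGR}, \cite{Kifer}) gives the logarithm of that time. The constant in front of the exponential has been computed by formal expansions (\cite{KN}, \cite{NC}). Sharp results have been proved for PDMPs that are designed to have a Gibbs invariant measure (\cite{Mon}, \cite{GN}).

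The same gap exists for diffusions with small noise. The Eyring--Kramers formula is a theorem for reversible diffusions \cite{BEGK}, and for irreversible ones whose invariant measure is of Gibbs type (\cite{LMS}, \cite{LPM}, \cite{BLM}). For a general drift, Day \cite{Day} obtained the sharp profile of the equilibrium density where the quasi-potential is regular. The formula for transitions through a saddle was derived formally by Maier and Stein \cite{MS} in the plane and by Bouchet and Reygner \cite{BR} in any dimension, and we are not aware of a proof. Two things stand in the way: the invariant measure is unknown, and the quasi-potential is in general not $C^2$ at the saddle.

We prove such a formula for switched systems in any dimension. If $\tau$ is the time needed to leave a well, then
\[
\EE\,\tau\sim\kappa^{-1}e^{\alpha v},
\]
where $v$ is the height of the barrier and $\kappa$ is given by (\ref{eq:kappa}) below. In a system with two wells, the masses of the wells are in the ratio $\kappa_1^{-1}e^{\alpha v_1}:\kappa_2^{-1}e^{\alpha v_2}$. When $v_1=v_2$ this identifies the limit of the invariant distributions, which large deviations cannot do.

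The method uses only test functions and positivity. Let $\mu$ be the normalized occupation measure of the process before the transition, and $V$ the quasi-potential. A Lyapunov function shows that $\mu$ is at most of size $e^{-\alpha V+o(\alpha)}$. Hence, if $\phi$ touches $V$ from below at a single point, only a neighbourhood of that point contributes to $\mu(e^{\alpha\phi})$. Let $\phi$ evolve by the Hamilton--Jacobi equation. The contact point slides back to the attractor and $\phi$ flattens to zero, while $\mu(e^{\alpha\phi})$ asymptotically solves a linear differential equation with terminal value one. This gives the profile of $\mu$. We use this profile only at a fixed distance from the saddle. Closer to the saddle we use sub- and supersolutions for the probability of crossing. They are built from the stable manifold of the saddle for the Hamiltonian flow, which is always smooth.

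Several ingredients are borrowed. Matching a forward and a backward expansion is the idea behind the formal computations quoted above. Error functions are the usual test functions at a saddle, and their construction from a Lagrangian manifold appears in \cite{BLM}. The correctors in the discrete variable are those of the perturbed test function method \cite{Evans}.

Section \ref{sec:notation} contains the hypotheses, and shows that they make $V$ smooth along the optimal path (Proposition \ref{prop:reg}). Section \ref{sec:occ} is devoted to the occupation measure (Proposition \ref{prop:apriori} and Theorem \ref{th:profile}). The main results are in Section \ref{sec:meta}: Theorem \ref{th:EK} on transition times and Theorem \ref{th:inv} on invariant distributions.

\section{Notation, hypotheses and basic results}
\label{sec:notation}

Throughout, $M$ is $\R^d$ or a flat torus of dimension $d\ge1$, $E$ is a finite set, and smooth means $C^\infty$. A function on $M\times E$ is viewed as an $\R^E$-valued function on $M$. A scalar function on $M$ is viewed as one that does not depend on $i\in E$. The letters $c,C$ denote positive constants that do not depend on $\alpha$.

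Let $\{F_i\}_{i\in E}$ be smooth vector fields and let $Q(x)=(a_{ij}(x))$ be a smooth irreducible rate matrix. We write $Z_t=(X_t,I_t)$ for the Markov process with generator
\begin{equation}\label{eq:gen}
(\cA g)_i=F_i\cdot dg_i+\alpha\sum_{j\neq i}a_{ij}(g_j-g_i)+\alpha^{-1}\tr(\sigma_iD^2g_i).
\end{equation}
Here $\sigma_i=\varsigma_i\varsigma_i^\top$ for smooth matrix fields $\varsigma_i$. The PDMP of the introduction is the case $\sigma_i=0$. Small noise diffusions are the case where $E$ has one element.

The \emph{Hamiltonian} $H(x,p)$ is the Perron eigenvalue of the matrix
\[
\sH(x,p)=Q(x)+\operatorname{diag}\big(p\cdot F_i(x)+p\cdot\sigma_i(x)p\big).
\]
It is smooth, and it is convex in $p$ because the Perron eigenvalue is a convex increasing function of the diagonal entries \cite{Cohen}. Let $r(x,p)$ and $\varpi(x,p)$ be its positive right and left eigenvectors, normalized by $\sum_ir_i=\operatorname{card}E$ and $\varpi\cdot r=1$. Then
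\begin{equation}\label{eq:Hp}
H(x,0)=0,\qquad r(x,0)=\one,\qquad H_p=\sum_i\varpi_ir_i\,(F_i+2\sigma_ip).
\end{equation}
The \emph{averaged vector field} is $\bar F(x)=H_p(x,0)$.

For a smooth scalar function $\phi$ we write $H[\phi](x)=H(x,d\phi(x))$, and we define $\sH[\phi]$, $r[\phi]$ and $\varpi[\phi]$ in the same way. We also set
\begin{gather*}
(\sT[\phi]b)_i=(F_i+2\sigma_id\phi)\cdot db_i+\tr(\sigma_iD^2\phi)\,b_i,\qquad(\sS b)_i=\tr(\sigma_iD^2b_i),\\
K[\phi]=\varpi[\phi]\cdot\sT[\phi]r[\phi].
\end{gather*}

\begin{lemma}\label{lem:alg}
Let $\phi,\psi$ be smooth scalar functions.
\begin{description}
\item[(i)] For smooth $b$, we have $\cA(e^{\alpha\phi}b)=e^{\alpha\phi}\big(\alpha\sH[\phi]b+\sT[\phi]b+\alpha^{-1}\sS b\big)$.
\item[(ii)] Every smooth $w$ can be written $w=(\varpi[\phi]\cdot w)\,r[\phi]+(\sH[\phi]-H[\phi])b$ with $b$ smooth.
\item[(iii)] If $d\phi(x)=d\psi(x)$ and $N=D^2(\psi-\phi)(x)$, then at $x$
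\[
K[\psi]-K[\phi]=\tfrac12\tr(H_{pp}N)+\varpi\cdot(\partial_pr)(NH_p).
\]
In particular $K[\psi](e)=\frac12\tr\big(H_{pp}(e,0)D^2\psi(e)\big)$ if $\bar F(e)=0$ and $d\psi(e)=0$.
\end{description}
\end{lemma}

\begin{proof}
Assertion (i) is a direct computation. Assertion (ii) holds because the Perron eigenvalue is simple, so that $\sH-H$ is invertible on the hyperplane orthogonal to $\varpi$.

For (iii), let the indices $k,l$ denote derivatives in $p_k,p_l$. The chain rule gives
$K[\psi]-K[\phi]=\sum_{k,l}N_{kl}\,\varpi\cdot(\sH_kr_l+\frac12\sH_{kl}r)$.
Differentiating $\sH r=Hr$ twice and pairing with $\varpi$ gives
\[
\varpi\cdot(\sH_{kl}r+\sH_kr_l+\sH_lr_k)=H_{kl}+H_k\,\varpi\cdot r_l+H_l\,\varpi\cdot r_k .
\]
Multiply by $N_{kl}/2$ and sum. For the last statement take $\phi=0$.
\end{proof}

We fix a relatively compact open set $D\subset M$, and let $\tau$ be the exit time of $X_t$ from $D$.

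\begin{assumption}[Standing assumption 1]\label{hyp1}\leavevmode
\begin{description}
\item[(i)] $\bar F$ has finitely many zeros in $\overline D$. They lie in $D$ and are hyperbolic. Exactly one of them, $x_*$, is attracting.
\item[(ii)] There is a smooth function $U$ with $\bar F\cdot dU<0$ at all other points of $\overline D$.
\item[(iii)] At each zero $e\ne x_*$ in $D$, there is a covector $\xi$ that vanishes on the stable subspace of $D\bar F(e)$ and satisfies $H_{pp}(e,0)(\xi,\xi)>0$.
\end{description}
\end{assumption}

For a PDMP, condition (iii) says that some $F_i(e)$ is not tangent to the stable manifold of $e$.

For $\delta\ge0$, let $L^\delta(x,\cdot)$ be the Legendre transform of $H(x,p)+\delta|p|^2$, and let $I^\delta(\varphi)=\int L^\delta(\varphi,\dot\varphi)\,dt$ for an absolutely continuous path $\varphi$. We call $I=I^0$ the \emph{action}. Each $L^\delta$ is nonnegative and vanishes only when $\dot\varphi=\bar F(\varphi)$. As $\delta\downarrow0$, $L^\delta$ increases to $L^0$.

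For $\delta>0$ the Lagrangian $L^\delta$ is smooth, convex and superlinear, and we use two classical facts \cite{Fathi}. The first is Tonelli's theorem: paths in a compact set with bounded $I^\delta$ are equicontinuous, and $I^\delta$ is lower semi-continuous for locally uniform convergence. The second is that the infimum $V^\delta(x)$ of $I^\delta$ over paths from $x_*$ to $x$ is locally Lipschitz and satisfies
\begin{equation}\label{eq:subsol}
H(x,dV^\delta)\le0\quad\text{almost everywhere.}
\end{equation}
The \emph{quasi-potential} is the lower semi-continuous function $V=\sup_{\delta>0}V^\delta$. For every path $\varphi$ from $x$ to $x'$, on a finite or infinite time interval,
\begin{equation}\label{eq:triangle}
V(x')\le V(x)+I(\varphi).
\end{equation}
We shall see that $V$ is the usual minimal action in the region of interest.

Let $\Omega$ be the open set of points whose forward $\bar F$-orbit stays in $D$ and tends to $x_*$, and let
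\[
v=\min_{\partial\Omega}V .
\]
By compactness $\min_{\partial\Omega}V^\delta$ increases to $v$. Every path from $x_*$ to the complement of $\Omega$ meets $\partial\Omega$, so
\begin{equation}\label{eq:outside}
V\ge v\quad\text{outside }\Omega .
\end{equation}

If $e$ is a hyperbolic zero of $\bar F$, then $(e,0)$ is a hyperbolic zero of the Hamiltonian flow $\dot x=H_p$, $\dot p=-H_x$. Its stable and unstable manifolds are smooth, Lagrangian, and contained in $\{H=0\}$. We write $\Lambda^u$ for the unstable manifold of $(x_*,0)$.

\begin{assumption}[Standing assumption 2]\label{hyp2}\leavevmode
\begin{description}
\item[(i)] $v$ is finite and is attained on $\partial\Omega$ at a single point $x_s$. This point is a zero of $\bar F$ with a one-dimensional unstable manifold, of eigenvalue $\lambda>0$. One branch of that manifold lies in $\Omega$ and the other leaves $\overline D$.
\item[(ii)] Up to time shifts, exactly one path $\gamma:\R\to M$ from $x_*$ to $x_s$ has action $v$. It is the projection of a Hamiltonian orbit $(\gamma,p)$ contained in $\Lambda^u\cap\Lambda^s$, where $\Lambda^s$ is the stable manifold of $(x_s,0)$.
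\item[(iii)] Along this orbit, the tangent spaces of $\Lambda^u$ and $\Lambda^s$ meet only in the direction of the flow. Along this orbit and at $(x_*,0)$, $\Lambda^u$ has no nonzero vertical tangent vector.
\end{description}
\end{assumption}

Both assumptions are in force for the rest of the paper.

\begin{remark}\label{rem:kalman}
Let $B=D\bar F(x_*)$. The tangent space of $\Lambda^u$ at $(x_*,0)$ is $\{x=\Gamma p\}$, where $\Gamma=\int_0^\infty e^{tB}H_{pp}(x_*,0)e^{tB^\top}dt$ solves
\begin{equation}\label{eq:lyap}
B\Gamma+\Gamma B^\top+H_{pp}(x_*,0)=0 .
\end{equation}
So condition (iii) at $(x_*,0)$ means that $\Gamma$ is positive definite. For a PDMP this is a bracket condition: the fields $F_i$ and their iterated brackets with $\bar F$ span $\R^d$ at $x_*$.

The rest of (iii) expresses that $\gamma$ is a nondegenerate minimizer. If $H$ is strictly convex and coercive in $p$, it is classical that minimizers are Hamiltonian orbits without focal points (see \cite{DD} for diffusions), so that only uniqueness and transversality are real conditions. We do not assume this, and two vector fields are allowed in any dimension.
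\end{remark}

\subsection{On Assumption \ref{hyp2}: regularity of the quasi-potential}

\begin{lemma}\label{lem:ell}
On a neighbourhood $\cU$ of $x_s$, with $\overline\cU\subset D$, there is a smooth function $\ell$ with the following properties.
\begin{description}
\item[(i)] The local stable manifold of $(x_s,0)$ is the graph of $-\ell\,d\ell$. In particular $H(x,-\ell\,d\ell)=0$.
\item[(ii)] $\{\ell=0\}$ is the local stable manifold of $x_s$ for $\bar F$, and $\{\ell<0\}=\Omega\cap\cU$.
\item[(iii)] $H_{pp}(d\ell,d\ell)=2\lambda$ at $(x_s,0)$, and
$d\ell\cdot H_p(x,-\ell\,d\ell)=-\big(\lambda+O(|x-x_s|)\big)\ell$.
\end{description}
\end{lemma}

\begin{proof}
Let $B_s=D\bar F(x_s)$ and $B_s^\top\xi=\lambda\xi$ with $\xi\neq0$. By Assumption \ref{hyp1}(iii), the number $k=H_{pp}(x_s,0)(\xi,\xi)$ is positive. The linearized Hamiltonian flow is $\dot x=B_sx+H_{pp}p$, $\dot p=-B_s^\top p$, and its stable subspace is $\{p=-(2\lambda/k)(\xi\cdot x)\xi\}$. So the local stable manifold is the graph of $-dW$, for a smooth $W$ with $W(x_s)=0$ and $D^2W(x_s)=(2\lambda/k)\,\xi\otimes\xi$.

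The zero section is invariant and carries the flow of $\bar F$. Hence $W$ and $dW$ vanish on the local stable manifold of $x_s$ for $\bar F$, which is a hypersurface. By Taylor's formula $W=\ell^2/2$, where $\ell$ is a smooth defining function of this hypersurface. Points on either side of it follow the corresponding branch of the unstable manifold. This gives (ii) for a suitable sign of $\ell$.

The first identity in (iii) follows from $d\ell\otimes d\ell=D^2W$ at $x_s$. For the second, the function $j(t)=H(x,t\,d\ell)$ vanishes at $0$ and at $-\ell$, so that $j'(-\ell)=-\frac12j''(0)\ell+O(\ell^2)$.
\end{proof}

We shall shrink $\cU$ whenever convenient.

\begin{proposition}\label{prop:reg}\leavevmode
\begin{description}
\item[(i)] We have $v>0$, $V>0$ away from $x_*$, and $V<v$ on $\gamma$.
\item[(ii)] Near $x_*$ and near each point of $\gamma$, $V$ is smooth and $H[V]=0$. Moreover $dV(\gamma(t))=p(t)$ and $D^2V(x_*)=\Gamma^{-1}$.
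\item[(iii)] We have $V+\ell^2/2\ge v$ on $\cU$. In $\{\ell<0\}$ equality holds exactly on $\gamma$. There the Hessian of $V+\ell^2/2$ has kernel $\R\dot\gamma$.
\end{description}
\end{proposition}

\begin{proof}
No orbit of $\bar F$ leaves $x_*$, so $v=I(\gamma)>0$.

\smallskip\noindent\emph{Step 1: minimizers.}
Let $V(x)<v$. We claim that some path on $(-\infty,0]$ from $x_*$ to $x$ has action $V(x)$, and we call such a path a minimizer.

Take $\delta_n\downarrow0$ and paths $\varphi_n$ from $x_*$ to $x$ with $I^{\delta_n}(\varphi_n)\le V(x)+1/n$. Extend them to $(-\infty,0]$ by the constant $x_*$. For large $n$ they stay in $\Omega$. By Tonelli's theorem a subsequence converges locally uniformly to a path $\varphi$ such that $I^\delta(\varphi)\le V(x)$ and $V^\delta(\varphi(t))\le V(x)$ for all $\delta>0$ and all $t$. Hence $I(\varphi)\le V(x)$, and $\varphi$ stays in the compact subset $\{V\le V(x)\}$ of $\Omega$. Limits of $\varphi(\cdot-t_n)$ with $t_n\to\infty$ have zero action, so they are complete orbits of $\bar F$ in this compact set. The only such orbit is $x_*$. Thus $\varphi(-\infty)=x_*$, and $I(\varphi)=V(x)$ by (\ref{eq:triangle}).

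The same argument gives a compactness property. If $x_n\to x$ and $\sup_nV(x_n)<v$, then minimizers ending at $x_n$ have a subsequence that converges locally uniformly to a path from $x_*$ to $x$ of action at most $\liminf V(x_n)$.

A minimizer of zero action is constant. So $V>0$ away from $x_*$, and the compact sets $\{V\le\eta\}$ shrink to $x_*$ as $\eta\downarrow0$.

\smallskip\noindent\emph{Step 2: near the saddle.}
The action of a Hamiltonian orbit in $\{H=0\}$ is $\int p\cdot dx$. So the orbit through $(x,-\ell\,d\ell)$ leads from $x\in\cU$ to $x_s$ with action $\ell(x)^2/2$. By (\ref{eq:triangle}), $V+\ell^2/2\ge v$.

For large $t$, $(\gamma(t),p(t))$ lies in the local stable manifold. Moreover $\ell(\gamma(t))\ne0$, since otherwise $p$ would vanish identically. Hence
\[
V(\gamma(t))\le I(\gamma|_{(-\infty,t]})=v-\ell(\gamma(t))^2/2<v .
\]
It follows that $V<v$ on all of $\gamma$. For large $t$ it also follows that $\ell(\gamma(t))<0$ and that equality holds in (iii). If $\cU$ is small, it contains no other points of $\gamma$. Conversely, suppose that equality holds at a point $x$ with $\ell(x)<0$. A minimizer ending at $x$, followed by the orbit above, has action $v$. It is therefore $\gamma$.

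\smallskip\noindent\emph{Step 3: smoothness.}
Since $\Lambda^u$ has no vertical tangent vector along the orbit, $\dot\gamma$ never vanishes. A loop of $\gamma$ would then have positive action, and erasing it would contradict $V(x_s)=v$. So, for each $t_0$, the set $\{x_*\}\cup\gamma((-\infty,t_0])$ is a simple compact arc. Over a neighbourhood $\mathcal N$ of this arc, a piece of $\Lambda^u$ is the graph of $d\mathcal V$, where $\mathcal V(x)$ is the action of the orbit of $\Lambda^u$ that ends above $x$. We have $H[\mathcal V]=0$, and $V\le\mathcal V$ by (\ref{eq:triangle}).

Let $x_n\to\gamma(t_0)$, and let $\varphi_n$ be minimizers ending at $x_n$. A limit of the $\varphi_n$, followed by the rest of $\gamma$, has action at most $v$. So $\varphi_n\to\gamma(t_0+\cdot)$ locally uniformly. By lower semi-continuity of the action on $[-t,0]$,
\[
\limsup_nI(\varphi_n|_{(-\infty,-t]})\le I(\gamma|_{(-\infty,t_0-t]}),
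\]
which is small when $t$ is large. By Step 1, $\varphi_n$ is then close to $x_*$ on $(-\infty,-t]$. Thus $\varphi_n$ lies in $\mathcal N$ for large $n$. In $\mathcal N$ we have $L^0(x,\dot x)\ge d\mathcal V\cdot\dot x$, so $V(x_n)=I(\varphi_n)\ge\mathcal V(x_n)$.

This shows that $V=\mathcal V$ near $\gamma(t_0)$. If $x_n\to x_*$, the minimizers stay near $x_*$ and the same conclusion holds. This proves (ii). Finally, the kernel in (iii) is the projection of $T\Lambda^u\cap T\Lambda^s$, which is $\R\dot\gamma$.
\end{proof}

On the largest open subset of $\{V<v\}$ where $V$ is smooth and $H[V]=0$, define the vector field
\[
Y=H_p(x,dV).
\]
By (\ref{eq:lyap}), $DY(x_*)=B+H_{pp}\Gamma^{-1}=-\Gamma B^\top\Gamma^{-1}$, so $x_*$ is a source of $Y$. Let $\cO$ be the open set of points $y$ whose backward orbit,
\[
\dot y_t=-Y(y_t),\qquad y_0=y,
\]
is defined for all $t\ge0$ and tends to $x_*$. It contains $x_*$ and $\gamma$. On $\cO$ we define the \emph{amplitude}
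\begin{equation}\label{eq:A}
A(y)=\sqrt{\det D^2V(x_*)}\;\exp\int_0^\infty\big(K[V]-\dv Y\big)(y_t)\,dt .
\end{equation}
The integral converges. Indeed $y_t\to x_*$ exponentially fast, and by Lemma \ref{lem:alg}(iii) and (\ref{eq:lyap}) both $K[V]$ and $\dv Y$ equal $-\tr B$ at $x_*$.

\section{Occupation measures}
\label{sec:occ}

Fix a closed ball $B_*\subset\cO$ centred at $x_*$ and a constant $\Theta>0$. Let
\begin{equation}\label{eq:range}
z\in B_*\times E,\qquad0<\beta\le\Theta e^{-\alpha v}.
\end{equation}
All limits are taken as $\alpha\to\infty$, and all estimates are uniform in $z$ and $\beta$. A quantity is called \emph{negligible} if it is $O(e^{-c\alpha})$ for some $c>0$. Set
\[
T=\EE_z\int_0^\tau e^{-\beta t}dt,\quad
\mu(g)=\frac1T\,\EE_z\int_0^\tau e^{-\beta t}g(Z_t)\,dt,\quad
\mu_\partial(g)=\frac1T\,\EE_z\big[e^{-\beta\tau}g(Z_\tau)\big].
\]
Then $\mu$ is a probability measure on $D\times E$, and $\mu_\partial$ is carried by $\partial D\times E$. For smooth $g$, Dynkin's formula reads
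\begin{equation}\label{eq:dynkin}
\mu(\cA g)=\beta\mu(g)+\mu_\partial(g)-g(z)/T .
\end{equation}
In particular $1/T=\beta+\mu_\partial(1)$.

\subsection{An a priori estimate}

\begin{proposition}\label{prop:apriori}\leavevmode
\begin{description}
\item[(i)] Let $\Sigma\subset\overline D$ be compact, and let $\psi$ be continuous on $\Sigma$ with $\psi<V$. Then $(\mu+\mu_\partial)(\one_\Sigma e^{\alpha\psi})$ is negligible.
\item[(ii)] $T\ge e^{\alpha(v-o(1))}$.
\item[(iii)] For large $\alpha$ and any starting point in $D\times E$, $X_t$ almost surely reaches $B_*\cup\partial D$.
\end{description}
\end{proposition}

\begin{proof}
Fix $\delta>0$ and a small $\eta>0$, and let $S=V^\delta$. The constants in terms $O(\eta)$ below do not depend on $\eta$. We construct a Lyapunov function of size $e^{\alpha(S+O(\eta))}$.

\smallskip\noindent\emph{Step 1: flattening.}
Let $\zeta:\R\to\R$ be smooth, with $0\le\zeta'\le1$ and $|\zeta(t)-t|\le\eta$, and constant near $S(e)$ for each zero $e$ of $\bar F$ in $D$. Since $H$ is convex in $p$ and $H(x,0)=0$, the function $\zeta\circ S$ still satisfies (\ref{eq:subsol}). It is constant on balls $B(e,2\rho)$, where $\rho$ can be taken as small as we like.

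By mollification and Jensen's inequality we obtain, for any $\eta_1>0$, a smooth function $S_1=S+O(\eta)$ that is constant on each $B(e,\rho)$ and satisfies $H[S_1]\le\eta_1$ on $\overline D$.

\smallskip\noindent\emph{Step 2: unstable zeros.}
Let $e\neq x_*$ be a zero. Choose coordinates near $e$ in which the local stable manifold is $\{x_u=0\}$, and let $q=|x_u|^2$ for an adapted Euclidean norm. If $\rho$ is small, then $\bar F\cdot dq\ge cq$ and $|dq|^2\le Cq$ on $B(e,\rho)$. By Assumption \ref{hyp1}(iii), $\tr(H_{pp}D^2q)>0$ at $(e,0)$. By Lemma \ref{lem:alg}(iii) we can therefore fix $\rho$ so that, for all small $\eps>0$,
\begin{equation}\label{eq:local}
H[-\eps q]\le0\quad\text{and}\quad K[-\eps q]\le-c\eps\qquad\text{on }B(e,\rho).
\end{equation}

On the shell $\rho/2\le|x-e|\le\rho$ we have $U>U(e)$ wherever $q=0$. After multiplying $q$ by a large constant, we can find $\eta'>0$, and then $\rho_0<\rho/2$, such that
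\begin{equation}\label{eq:shell}
U-U(e)+q>\eta'\ \text{ on the shell},\qquad U-U(e)+q<\eta'\ \text{ on }\overline B(e,\rho_0).
\end{equation}

\smallskip\noindent\emph{Step 3: the Lyapunov function.}
Let $D'$ be the complement in $\overline D$ of the balls $B(e,\rho_0)$, including the one around $x_*$. Choose $\eps$ so small that $H[\eps U/\eta]<0$ on $D'$, and let $S_2=(1-\eta)S_1+\eps U$. By convexity $H[S_2]<0$ on $D'$ if $\eta_1$ is small. Let $\phi_e=S_2(e)+\eps(\eta'-q)$. By (\ref{eq:shell}), $\phi_e<S_2$ on the shell and $\phi_e>S_2$ on $\overline B(e,\rho_0)$.

By Lemma \ref{lem:alg}(ii) there is a smooth $b_e$ such that $g_e=e^{\alpha\phi_e}(r[\phi_e]+\alpha^{-1}b_e)$ satisfies
\[
\cA g_e=\alpha H[\phi_e]\,g_e+e^{\alpha\phi_e}\big(K[\phi_e]\,r[\phi_e]+O(\alpha^{-1})\big).
\]
By (\ref{eq:local}), $\cA g_e\le-ce^{\alpha\phi_e}$ for large $\alpha$. Take cutoffs $0\le\chi_e\le1$, supported in $B(e,\rho)$ and equal to $1$ on $B(e,\rho/2)$, and set
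\[
g=e^{\alpha S_2}r[S_2]+\sum_{e\ne x_*}\chi_eg_e .
\]
The image of the first term under $\cA$ is at most $-c\alpha e^{\alpha S_2}$ on $D'$. It is $O(\alpha e^{\alpha S_2})$ on $B(e,\rho_0)$, where $\cA g_e$ dominates it if $e\ne x_*$. The derivatives of $\chi_e$ contribute $O(\alpha e^{\alpha\phi_e})$ on the shell, where the first term dominates. Near $x_*$ we have $S_2=O(\eta)$. Thus, for large $\alpha$,
\begin{equation}\label{eq:lyapunov}
\cA g\le-e^{\alpha S_2}+e^{\alpha O(\eta)}\one_{B(x_*,\rho_0)},\qquad ce^{\alpha S_2}\le g\le e^{\alpha(S+O(\eta))}\qquad\text{on }\overline D .
\end{equation}
Taking $\rho$ smaller than the radius of $B_*$, this proves (iii).

\smallskip\noindent\emph{Step 4: conclusion.}
Let $v'=\max_{B_*}V<v$. Insert (\ref{eq:lyapunov}) into (\ref{eq:dynkin}). As $\eta$ is arbitrary, for each $\delta$ we get
\begin{equation}\label{eq:UB}
(\mu+\mu_\partial)\big(e^{\alpha V^\delta}\big)\le e^{o(\alpha)}\big(1+e^{\alpha v'}/T\big).
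\end{equation}
Since $\min_{\partial D}V^\delta$ increases to a limit that is at least $v$, it follows that
\[
1/T=\beta+\mu_\partial(1)\le\beta+e^{-\alpha(v-o(1))}\big(1+e^{\alpha v'}/T\big).
\]
This gives (ii). The right-hand side of (\ref{eq:UB}) is therefore $e^{o(\alpha)}$. In the situation of (i), compactness gives a $\delta$ with $V^\delta>\psi$ on $\Sigma$, and (i) follows.
\end{proof}

We record two consequences. First, the marginal of $\mu$ on $M$ converges to the Dirac mass at $x_*$. Second, by (\ref{eq:dynkin}),
\begin{equation}\label{eq:almost}
\mu(\cA g)\ \text{ is negligible}
\end{equation}
for smooth functions $g=O(e^{\alpha V})$ supported in a fixed compact subset of $\cO$.

\subsection{The profile of the occupation measure}

The next theorem says that on $\cO$, and at the scale $\alpha^{-1/2}$, the measure $\mu$ behaves like the density
\[
(\alpha/2\pi)^{d/2}A(x)\,\varpi_i[V](x)\,e^{-\alpha V(x)} .
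\]

\begin{theorem}\label{th:profile}
Let $y\in\cO$.
\begin{description}
\item[(i)] Let $\phi$ be smooth near $y$, and suppose that $V-\phi$ has a nondegenerate minimum at $y$, with value $0$. For continuous $w$ supported in a small neighbourhood of $y$,
\[
\mu(e^{\alpha\phi}w)\longrightarrow\frac{A(y)\,\big(\varpi[V]\cdot w\big)(y)}{\sqrt{\det D^2(V-\phi)(y)}} .
\]
\item[(ii)] For $i\in E$ and continuous $f$ with compact support in $\R^d$,
\[
\int f\big(\sqrt\alpha(x-y)\big)e^{\alpha V(x)}\mu(dx,i)\longrightarrow(2\pi)^{-d/2}A(y)\,\varpi_i[V](y)\int f .
\]
\end{description}
\end{theorem}

\subsubsection*{Proof of Theorem \ref{th:profile}}

\emph{Step 1: transport of the phase.}
We solve
\[
\partial_t\phi_t=H[\phi_t],\qquad\phi_0=\phi,
\]
near the backward orbit $y_t$, by the method of characteristics. Since $V$ is a stationary solution, $V-\phi_t$ vanishes to second order at $y_t$. Its Hessian $N_t$ at $y_t$ solves the Riccati equation
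\begin{equation}\label{eq:riccati}
\dot N=N\,DY+DY^\top N-NH_{pp}N ,
\end{equation}
with coefficients evaluated at $(y_t,dV(y_t))$. The inverse $\Gamma_t=N_t^{-1}$ solves the linear equation
\[
\dot\Gamma_t=-DY\,\Gamma_t-\Gamma_t\,DY^\top+H_{pp}.
\]
This equation preserves positive definiteness. So $N_t$ exists and is positive definite for all $t\ge0$. The characteristics therefore do not focus, and $\phi_t$ is smooth near $y_t$ for all $t\ge0$.

Since $x_*$ is a source of $Y$, $\Gamma_t$ converges to the unique stationary solution of the limiting equation. By (\ref{eq:lyap}) this solution is $\Gamma$. Consequently, as $t\to\infty$,
\begin{equation}\label{eq:flat}
D^2\phi_t(y_t)\to0,\qquad a(t):=\frac{A(y_t)}{\sqrt{\det N_t}}\to1 .
\end{equation}
By (\ref{eq:A}) and (\ref{eq:riccati}),
\begin{equation}\label{eq:adot}
\dot a/a=\tfrac12\tr(H_{pp}N_t)-K[V](y_t).
\end{equation}

\smallskip\noindent\emph{Step 2: bounded times.}
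Fix $t_1>0$. For $t\le t_1$, let $\chi_t\geq0$ be a cutoff, smooth in $(t,x)$ and equal to $1$ near $y_t$. We take it supported in a small ball where $\phi_t<V$ except at $y_t$. Write $r_t=r[\phi_t]$, $\varpi_t=\varpi[\phi_t]$ and
\[
g_t=\chi_te^{\alpha\phi_t}r_t,\qquad m(t)=\mu(g_t).
\]
By Proposition \ref{prop:apriori}(i), the measure $\chi_te^{\alpha\phi_t}\mu$ has negligible mass outside any neighbourhood of $y_t$. We claim that, for continuous $w$,
\begin{equation}\label{eq:index}
\mu(\chi_te^{\alpha\phi_t}w)=(\varpi_t\cdot w)(y_t)\,m(t)+o(1+m(t)).
\end{equation}
We may assume that $w$ is smooth, and decompose it as in Lemma \ref{lem:alg}(ii). The term $(\varpi_t\cdot w)r_t$ gives the right-hand side, by concentration at $y_t$. The term $H[\phi_t]b$ gives $o(1+m)$, because $H[\phi_t](y_t)=0$. For the term $\sH[\phi_t]b$, apply (\ref{eq:almost}) to $\chi_te^{\alpha\phi_t}b$. By Lemma \ref{lem:alg}(i), this term gives $O(\alpha^{-1})m+o(1)$. This proves the claim.

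Next, since $\partial_t\phi_t=H[\phi_t]$, we have near $y_t$
\[
(\partial_t-\cA)g_t=e^{\alpha\phi_t}\big(\partial_tr_t-\sT[\phi_t]r_t+O(\alpha^{-1})\big).
\]
The terms with derivatives of $\chi_t$ have negligible integral. By (\ref{eq:almost}) and (\ref{eq:index}),
\[
\dot m=\big(\varpi_t\cdot\partial_tr_t-K[\phi_t]\big)(y_t)\,m+o(1+m),
\]
uniformly for $t\le t_1$.

At $y_t$ we have $H_x+D^2V\,H_p=0$. Therefore $\partial_td\phi_t=H_x+D^2\phi_t\,H_p=-N_tH_p$, and $\partial_tr_t=-(\partial_pr)(N_tH_p)$. By Lemma \ref{lem:alg}(iii) with $\psi=V$, the coefficient of $m$ is the right-hand side of (\ref{eq:adot}). Gronwall's lemma now gives
\begin{equation}\label{eq:gronwall}
\frac{m(0)}{a(0)}=\frac{m(t_1)}{a(t_1)}+o\big(1+m(t_1)\big).
\end{equation}

\smallskip\noindent\emph{Step 3: long times.}
It remains to show that $m(t_1)$ is close to $1$ when $t_1$ is large. Let $q$ be a positive definite quadratic form with $dq(\xi)\cdot B\xi\le-3|\xi|^2$. Put $p_t=dV(y_t)$. Choose $c_0>0$ such that $c_0q(\xi)\le|\xi|^2$ and $|p_t|=o(e^{-2c_0t})$.

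Given a small $\delta>0$, set, for $t\ge t_1$,
\[
\delta_t=\delta e^{-c_0(t-t_1)},\qquad\xi=x-y_t,\qquad\phi_t^\pm(x)=V(y_t)+p_t\cdot\xi\pm\delta_t\,q(\xi).
\]
We take $t_1$ so large that $|p_t|\le\delta_t^2$ for $t\ge t_1$. By (\ref{eq:flat}) we can also arrange that
\begin{equation}\label{eq:sandwich}
\phi_{t_1}^-\le\phi_{t_1}\le\phi_{t_1}^+\quad\text{near }y_{t_1}.
\end{equation}

We have $\dot y_t=-H_p$, $\dot p_t=H_x$ and $H=0$ at $(y_t,p_t)$. Moreover $H_{xx}(x,p)=O(|p|)$. So Taylor's formula gives
\begin{multline*}
\pm\big(\partial_t\phi_t^\pm-H[\phi_t^\pm]\big)=\\
\delta_t\Big(-c_0q(\xi)-dq(\xi)\cdot\big(H_p(x,p_t)-H_p(y_t,p_t)\big)\Big)+O(\delta_t^2|\xi|^2).
\end{multline*}
Since $H_{px}(x_*,0)=B$, this is nonnegative on a small ball around $x_*$ that does not depend on $\delta$. On this ball $V-\phi_t^\pm$ is uniformly convex, with minimum $0$ at $y_t$.

Let $\chi\ge0$ be a cutoff supported in the ball and equal to $1$ near $x_*$. Set
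\[
m^\pm(t)=\mu\big(\chi e^{\alpha\phi_t^\pm}r[\phi_t^\pm]\big).
\]
Because $r(x,0)=\one$, the function $r[\phi_t^\pm]-\one$ and its derivatives are $O(\delta_t)$. So is $D^2\phi_t^\pm$. By Lemma \ref{lem:alg}(i), Proposition \ref{prop:apriori}(i) and (\ref{eq:almost}),
\[
\pm\dot m^\pm\ge-C\delta_t\,m^\pm-Ce^{-c\alpha}\qquad\text{for all }t\ge t_1,
\]
where the constant in front of $\delta_t$ does not depend on $\delta$.

At time $t=\alpha$ the function $\alpha\phi_t^\pm$ is uniformly small, so $m^\pm(\alpha)=\mu(\chi)+o(1)\to1$. Integrating over $[t_1,\alpha]$ gives
\[
m^+(t_1)\le e^{C\delta}+o(1),\qquad m^-(t_1)\ge e^{-C\delta}-o(1).
\]
The three integrals $m(t_1)$ and $m^\pm(t_1)$ are concentrated at $y_{t_1}$, and their factors $r$ are $1+O(\delta)$ there. By (\ref{eq:sandwich}), $m(t_1)=1+O(\delta)+o(1)$.

\smallskip\noindent\emph{Step 4: conclusion.}
By (\ref{eq:flat}) and (\ref{eq:gronwall}), and since $\delta$ is arbitrary, $m(0)\to a(0)$. Together with (\ref{eq:index}) this proves (i).

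For the phases $\phi=V-\frac12|x-y'|^2$, all the choices above can be made uniformly for $y'$ near $y$, with $y'$ in the role of $y$. So (i) applies with $y'=y+\xi/\sqrt\alpha$, for any fixed $\xi\in\R^d$. Let $n_\alpha$ be the image under $x\mapsto\sqrt\alpha(x-y)$ of the measure $e^{\alpha V}\mu(\cdot,i)$, cut off near $y$. We obtain
\[
\int e^{-|u-\xi|^2/2}\,n_\alpha(du)\to A(y)\,\varpi_i[V](y)\qquad\text{for all }\xi .
\]
Thus the Laplace transform of $e^{-|u|^2/2}n_\alpha(du)$ converges to that of $A(y)\varpi_i[V](y)$ times the standard Gaussian law. This implies weak convergence, and hence (ii).\qed

\section{Metastability under fast switching}
\label{sec:meta}

\subsection{Transition times}

\begin{theorem}\label{th:EK}
Under Assumptions \ref{hyp1} and \ref{hyp2}, the limit
\begin{equation}\label{eq:kappa}
\kappa=\frac{\lambda}{2\pi}\,\lim_{t\to\infty}\frac{A(\gamma(t))}{\sqrt{\big|\det\big(D^2V+\ell\,D^2\ell\big)(\gamma(t))\big|}}
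\end{equation}
exists and lies in $(0,\infty)$. As $\alpha\to\infty$, uniformly for $z\in B_*\times E$,
\[
\EE_z\,\tau=(1+o(1))\,\kappa^{-1}e^{\alpha v},
\]
and $\kappa e^{-\alpha v}\tau$ converges in law to an exponential variable of mean one.
\end{theorem}

Nothing is assumed about the regularity of $V$ at the saddle. When its Hessian has a nondegenerate limit along $\gamma$, the term $\ell\,D^2\ell$ disappears, and (\ref{eq:A}) gives the following.

\begin{corollary}\label{cor:BR}
Suppose in addition that $D^2V(\gamma(t))$ converges to an invertible matrix $V_s''$ as $t\to\infty$. Then
\[
\kappa=\frac\lambda{2\pi}\sqrt{\frac{\det D^2V(x_*)}{|\det V_s''|}}\;\exp\int_{-\infty}^{\infty}\big(K[V]-\dv Y\big)(\gamma(t))\,dt .
\]
\end{corollary}

For a diffusion we have $Y=F+2\sigma\,dV$ and $K[V]=\tr(\sigma D^2V)$, and this is the formula of Bouchet and Reygner \cite{BR}.

\begin{example}\label{ex:1d}
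Take $d=1$, $E=\{1,2\}$, $\sigma_i=0$ and $F_1>0>F_2$. Between $x_*$ and $x_s$ we have $V'=a_{12}/F_1+a_{21}/F_2$. The functions $e^{-\alpha V}/|F_i|$ solve the stationary forward equation exactly. Testing that equation against $e^{\alpha V}u\,r[V]$, for scalar $u$, shows that $A\varpi_i[V]$ is a constant multiple of $1/|F_i|$. With $J=1/F_1-1/F_2$ we get
\[
\kappa=\frac\lambda{2\pi}\,\frac{J(x_s)}{J(x_*)}\sqrt{\frac{V''(x_*)}{|V_s''|}} .
\]
\end{example}

\begin{example}
Append to Example \ref{ex:1d} a variable $y$ with $\dot y=x-y$, as in models where a protein is produced from its messenger. There are two vector fields in the plane, and $H$ is nowhere strictly convex. We check that Assumption \ref{hyp2}(iii) holds nevertheless.

The condition at $x_*$ is clear from Remark \ref{rem:kalman}. The optimal path is the one-dimensional one, with momentum $p_y=0$. Let $(\delta x,\delta y,\delta p_x,\delta p_y)$ solve the linearized Hamiltonian equations along it, and put $\eta=\delta p_x-V''\delta x$, with $V$ as in Example \ref{ex:1d}. A computation gives
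\[
\dot\eta=-Y'\eta-\delta p_y,\qquad\frac d{dt}\big(\eta\,\delta x+\delta p_y\,\delta y\big)=H_{p_xp_x}\,\eta^2 ,
\]
and $H_{p_xp_x}>0$. A solution tangent to $\Lambda^u$ decays at $-\infty$. If it is vertical at some time, or if it decays at $+\infty$, then $\eta$ and $\delta p_y$ must vanish. The solution is then a multiple of the flow direction, which is not vertical.
\end{example}

\subsubsection*{Proof of Theorem \ref{th:EK}}

We shall show that, uniformly in the range (\ref{eq:range}),
\begin{equation}\label{eq:flux}
e^{\alpha v}\mu_\partial(1)\longrightarrow\kappa .
\end{equation}
This implies the theorem. Indeed, (\ref{eq:flux}) reads $\EE_ze^{-\beta\tau}=(\kappa+o(1))e^{-\alpha v}T$, while $\beta T=1-\EE_ze^{-\beta\tau}$. Letting $\beta\downarrow0$ gives the mean. Taking $\beta=\vartheta\kappa e^{-\alpha v}$ gives $\EE_ze^{-\beta\tau}\to1/(1+\vartheta)$ for every $\vartheta>0$, which is the convergence in law.

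\smallskip\noindent\emph{Step 1: barriers at the saddle.}
We work on $\cU$, which we take disjoint from $B_*$. Let $W=\ell^2/2$, and write $r,\varpi,\sH,\sT,K$ for $r[-W]$, $\varpi[-W]$, and so on. By Lemma \ref{lem:ell}, $\sH r=0$, and $r=\one$ on $\{\ell=0\}$. So for $\theta\in\R$ the function
\[
b=\frac{\one-r}{\ell}+\theta r
\]
is smooth. Let $\Phi$ be the standard normal distribution function and $G=(2\pi\alpha)^{-1/2}e^{-\alpha W}$. For a smooth $b'$ to be chosen, set
\[
h=\Phi(\sqrt\alpha\,\ell)+G\,(b+\alpha^{-1}b').
\]

Let $f_i=F_i\cdot d\ell-\ell\,d\ell\cdot\sigma_id\ell$. Then $\cA\Phi(\sqrt\alpha\,\ell)=G(\alpha f+\sS\ell)$. Also $\sH\one=-\ell f$, so that $\sH b=-f$. By Lemma \ref{lem:alg}(i) the terms of order $\alpha$ cancel, and
\[
\cA h=G\big(\sS\ell+\sT b+\sH b'+O(\alpha^{-1})\big).
\]
By Lemma \ref{lem:alg}(ii) we can choose $b'$ so that
\[
\cA h=G\big((k+\theta K)\,r+O(\alpha^{-1})\big),
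\]
where $k$ is a smooth scalar function that does not depend on $\theta$. By Lemmas \ref{lem:alg}(iii) and \ref{lem:ell}(iii), $K(x_s)=-\lambda$. Hence, after shrinking $\cU$, there is $\theta_0>0$ such that for large $\alpha$
\begin{equation}\label{eq:sign}
\cA h\le0\ \text{ if }\theta=\theta_0,\qquad\cA h\ge0\ \text{ if }\theta=-\theta_0 .
\end{equation}
From now on $\theta=\pm\theta_0$.

Write $t_-=\min(t,0)$. The Gaussian tail estimate gives
\begin{equation}\label{eq:hbounds}
\begin{aligned}
|h|+\alpha^{-1}|dh|&\le Ce^{-\alpha\ell_-^2/2}&&\text{on }\cU,\\
|h-1|+\alpha^{-1}|dh|&\le Ce^{-\alpha W}&&\text{on }\{\ell>0\}.
\end{aligned}
\end{equation}
Locally uniformly on $\{\ell<0\}$ we have $\Phi(\sqrt\alpha\,\ell)=G\,(|\ell|^{-1}+O(\alpha^{-1}))$, and therefore
\begin{equation}\label{eq:hasym}
h=\frac G{|\ell|}\big((1+\theta|\ell|)\,r+O(\alpha^{-1})\big),\qquad\alpha^{-1}dh_i=-h_i\,dW+O(\alpha^{-1}G).
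\end{equation}

\smallskip\noindent\emph{Step 2: a global test function.}
Consider the compact sets
\[
\Sigma^-=\{V\le v\}\cap\overline\Omega,\qquad\Sigma^+=\{V\le v\}\cap(\overline D\setminus\Omega).
\]
By Assumption \ref{hyp2}(i) they meet only at $x_s$. Let $\omega:M\setminus\{x_s\}\to[0,1]$ be smooth, equal to $0$ near $\Sigma^-\setminus\{x_s\}$ and to $1$ near $\Sigma^+\setminus\{x_s\}$. Let $0\le\chi\le1$ be a cutoff supported in $\cU$ and equal to $1$ near $x_s$.

By Lemma \ref{lem:ell}(iii), $\ell$ increases along the part of $\gamma$ that lies in $\cU$. Fix $t$ so large that $\chi=1$ near $\gamma([t,\infty))$, and put
\[
y=\gamma(t),\qquad s=\ell(y)<0,\qquad u=\Phi\big(\sqrt\alpha(\ell-s)\big).
\]
We also require that $\theta_0|s|<1$. Our test function is
\[
\hat h=\chi uh+(1-\chi)\omega .
\]
It is bounded and vanishes on $B_*$, so $\hat h(z)=0$ and $\beta\mu(\hat h)=o(e^{-\alpha v})$. On $\partial D$ it equals $\omega$, which is $1$ outside a compact set where $V>v$. By Proposition \ref{prop:apriori}(i) and (\ref{eq:dynkin}),
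\begin{equation}\label{eq:balance}
\mu_\partial(1)=\mu(\cA\hat h)+o(e^{-\alpha v}).
\end{equation}
Define $R=\cA(uh)-u\,\cA h$. Then
\begin{equation}\label{eq:four}
\cA\hat h=\chi u\,\cA h+\chi R+[\cA,\chi](uh-\omega)+(1-\chi)\cA\omega .
\end{equation}
The first term has a sign, by (\ref{eq:sign}).

\smallskip\noindent\emph{Step 3: the last two terms.}
The last term of (\ref{eq:four}) is bounded, and it is supported in a compact set where $V>v$. So its integral is $o(e^{-\alpha v})$.

The commutator is supported on the support of $d\chi$, and it is bounded by $C(|uh-\omega|+\alpha^{-1}|d(uh-\omega)|)$. We show that near each point $x\in\operatorname{supp}d\chi$ it is $O(e^{\alpha\psi})$ for some continuous $\psi<V-v$. There are three cases, in which we use (\ref{eq:hbounds}).
\begin{itemize}
\item If $V(x)>v$, take $\psi=0$.
\item If $x\in\Sigma^+$, then $\ell(x)>0$, because $\{\ell=0\}\subset\partial\Omega$ and $x\ne x_s$. Near $x$ we have $\omega=1$ and $V\ge v$. Take $\psi=-W$.
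\item If $x\in\Sigma^-$, then $\ell(x)<0$, and $\omega=0$ near $x$. Take $\psi=-W-(\ell-s)_-^2/2$. By Proposition \ref{prop:reg}(iii), $\psi(x)<V(x)-v$ unless $x\in\gamma([t,\infty))$. That arc does not meet the support of $d\chi$.
\end{itemize}
By compactness and Proposition \ref{prop:apriori}(i), the integral of the commutator is $o(e^{-\alpha v})$.

\smallskip\noindent\emph{Step 4: the main term.}
We have
\[
R_i=\big(F_i\cdot du+\alpha^{-1}\tr(\sigma_iD^2u)\big)h_i+2\alpha^{-1}du\cdot\sigma_idh_i,
\]
where $du=(\alpha/2\pi)^{1/2}e^{-\alpha(\ell-s)^2/2}d\ell$. By (\ref{eq:hbounds}),
\[
|R|\le C\sqrt\alpha\,e^{-\alpha(\ell_-^2+(\ell-s)^2)/2}.
\]
By (\ref{eq:outside}) and Proposition \ref{prop:reg}(iii), the function $V+\ell_-^2/2+(\ell-s)^2/2$ exceeds $v$ on $\cU\setminus\{y\}$. So, up to $o(e^{-\alpha v})$, only a neighbourhood of $y$ contributes to $\mu(\chi R)$.

Near $y$ put $\phi=v-W-(\ell-s)^2/2$. By (\ref{eq:hasym}),
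\[
e^{\alpha v}R_i=\frac{e^{\alpha\phi}}{2\pi|\ell|}\Big((1+\theta|\ell|)\,r_i\,(F_i-2\sigma_idW)\cdot d\ell+O(|\ell-s|+\alpha^{-1})\Big).
\]
Let $N=D^2(V+W)(y)$. It is positive semidefinite with kernel $\R\dot\gamma(t)$, and $d\ell\cdot\dot\gamma(t)>0$. So $V-\phi$ has a nondegenerate minimum $0$ at $y$, with Hessian $N+d\ell\otimes d\ell$. The determinant is affine along a perturbation of rank one, and $\det N=0$. Hence
\[
\det(N+d\ell\otimes d\ell)=-\det(N-d\ell\otimes d\ell)=\big|\det(D^2V+\ell\,D^2\ell)(y)\big| .
\]
At $y$ we have $dV=-dW$, so (\ref{eq:Hp}) gives $\sum_i\varpi_ir_i(F_i-2\sigma_idW)=\dot\gamma(t)$. Theorem \ref{th:profile}(i) now yields
\[
e^{\alpha v}\mu(\chi R)\to(1+\theta|s|)\,\kappa(t),\qquad
\kappa(t)=\frac{d\ell\cdot\dot\gamma(t)}{2\pi|s|}\,\frac{A(y)}{\sqrt{|\det(D^2V+\ell\,D^2\ell)(y)|}} .
\]
Note that $0<\kappa(t)<\infty$.

\smallskip\noindent\emph{Step 5: conclusion.}
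Combine (\ref{eq:sign}), (\ref{eq:balance}) and (\ref{eq:four}) for the two values of $\theta$. For every large $t$ we get
\[
(1-\theta_0|s|)\,\kappa(t)\le\liminf_{\alpha\to\infty}e^{\alpha v}\mu_\partial(1)\le\limsup_{\alpha\to\infty}e^{\alpha v}\mu_\partial(1)\le(1+\theta_0|s|)\,\kappa(t).
\]
The two middle terms do not depend on $t$. One value of $t$ shows that they are positive and finite. Letting $t\to\infty$, so that $s\to0$, shows that they are equal and that $\kappa(t)$ converges to their common value. Finally $d\ell\cdot\dot\gamma(t)/|s|\to\lambda$ by Lemma \ref{lem:ell}(iii). This proves (\ref{eq:kappa}) and (\ref{eq:flux}).\qed

\subsection{Invariant distributions of bistable systems}

Let $M_0\subset M$ be a relatively compact open set that the process never leaves. For instance, $M_0$ may be the whole torus. For a PDMP, it may be a smooth bounded domain of $\R^d$ on whose boundary all the $F_i$ point inward.

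Suppose that $\bar F$ has two attracting zeros $x_1,x_2$ in $M_0$. Let $B_1,B_2$ be small closed balls around them, and suppose that Assumptions \ref{hyp1} and \ref{hyp2} hold for both
\[
D_1=M_0\setminus B_2\qquad\text{and}\qquad D_2=M_0\setminus B_1 .
\]
We index by $j=1,2$ the objects attached to $D_j$. The balls are taken so small that $B_j\subset\cO_j$, so that $B_j$ can play the role of $B_*$. Set
\[
\mathsf w_j=\frac{\kappa_j^{-1}e^{\alpha v_j}}{\kappa_1^{-1}e^{\alpha v_1}+\kappa_2^{-1}e^{\alpha v_2}} .
\]

\begin{theorem}\label{th:inv}
For each $\alpha$, let $\Pi_\alpha$ be any invariant distribution of the process on $M_0\times E$. The following hold as $\alpha\to\infty$, for $j=1,2$.
\begin{description}
\item[(i)] If $\Sigma\subset\Omega_j$ is a compact neighbourhood of $x_j$, then
\[
\Pi_\alpha(\Sigma\times E)=(1+o(1))\,\mathsf w_j .
\]
\item[(ii)] If $y\in\cO_j$, $i\in E$, and $f$ is continuous with compact support, then
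\[
\frac1{\mathsf w_j}\int f\big(\sqrt\alpha(x-y)\big)e^{\alpha V_j(x)}\,\Pi_\alpha(dx,i)\longrightarrow(2\pi)^{-d/2}A_j(y)\,\varpi_i[V_j](y)\int f .
\]
\end{description}
In particular, if $v_1=v_2$, the marginal of $\Pi_\alpha$ on $M$ converges weakly to
\[
\frac{\kappa_2\,\delta_{x_1}+\kappa_1\,\delta_{x_2}}{\kappa_1+\kappa_2}.
\]
\end{theorem}

\begin{proof}
We use the classical decomposition into cycles (see \cite{FW}). Start the process with law $\Pi_\alpha$. Let $\tau_0$ be the first time at which $X_t\in B_1\cup B_2$, and let $\tau_{n+1}$ be the first time after $\tau_n$ at which $X_t$ lies in the other ball. By Proposition \ref{prop:apriori}(iii), $\tau_0$ is almost surely finite. We can therefore choose $0<\beta\le e^{-\alpha^2}$ such that $\EE(1-e^{-\beta\tau_0})\le e^{-\alpha^2}$.

Invariance gives $\Pi_\alpha(g)=\beta\,\EE\int_0^\infty e^{-\beta t}g(Z_t)\,dt$. Cut this integral at the times $\tau_n$. By the strong Markov property,
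\[
\Pi_\alpha=\Pi^0+\sum_{j=1,2}\int T_j(z)\,\mu_j^z\;\nu_j(dz).
\]
Here $\Pi^0$ has mass at most $e^{-\alpha^2}$, and $T_j(z)$ and $\mu_j^z$ are the quantities of Section \ref{sec:occ} for $D_j$ and the starting point $z$. The measure $\nu_j$ on $B_j\times E$ is given by
\[
\nu_j(g)=\beta\sum_{n\ge0}\EE\big[e^{-\beta\tau_n}g(Z_{\tau_n})\,\one_{\{X_{\tau_n}\in B_j\}}\big].
\]

The balls are visited alternately, so $|\nu_1(1)-\nu_2(1)|\le\beta$. By (\ref{eq:flux}) and the identity $1/T=\beta+\mu_\partial(1)$, we have $T_j(z)=(1+o(1))\kappa_j^{-1}e^{\alpha v_j}$ uniformly in $z$. Since $\Pi_\alpha$ has mass one,
\[
\Pi_\alpha=\Pi^0+(1+o(1))\,\mathsf w_1\bar\mu_1+(1+o(1))\,\mathsf w_2\bar\mu_2,
\]
where $\bar\mu_j$ is an average of the measures $\mu_j^z$. Proposition \ref{prop:apriori}(i) and Theorem \ref{th:profile} are uniform in $z$, so they hold for $\bar\mu_j$.

It remains to see that the other well does not interfere. Take $j=1$ and a compact set $\Sigma\subset\Omega_1$. Then $V_2\ge v_2$ on $\Sigma$ by (\ref{eq:outside}), and so
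\[
\frac{\mathsf w_2}{\mathsf w_1}\,\bar\mu_2(\Sigma\times E)\le Ce^{\alpha(v_2-v_1)}e^{-\alpha(v_2-o(1))}=e^{-\alpha(v_1-o(1))}.
\]
This is negligible. It remains so after multiplication by $e^{\alpha V_1}$ near a point $y\in\cO_1$, because $V_1(y)<v_1$. Both assertions follow, and the case $j=2$ is symmetric.
\end{proof}

\begin{remark}
Three questions are left open. Theorem \ref{th:inv}(ii) describes $\Pi_\alpha$ at the scale $\alpha^{-1/2}$, and we do not prove that the smooth densities of \cite{BT23} obey the same asymptotics pointwise. We do not prove that Assumption \ref{hyp2} is generic. Finally, we do not treat attractors or saddles other than equilibria.
\end{remark}

\end{document}
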